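\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pf}{p_{\rm f}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Frozen factors of random hypergraphs\\ and the algorithmic threshold in Shamir's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

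\begin{abstract}
A random $k$-uniform hypergraph has a perfect matching once it has about $n\ln n$ edges, and a random graph has a triangle factor once the edge probability is about $n^{-2/3}(\ln n)^{1/3}$. The known proofs give no efficient way of finding these structures. We determine, up to a factor $n^{o(1)}$, the density at which stable algorithms can find them. It is $n^{k/2}$ edges for perfect matchings, edge probability $n^{-3/5}$ for triangle factors, and an explicit power of $n$ for every clique factor of a uniform hypergraph. Above this density we give a stable polynomial-time algorithm. Below it stable algorithms fail, and at the existence threshold so do polynomials of nearly linear degree. For perfect matchings, a reduction extends the lower bound to all polynomial-time algorithms, assuming that a sparse version of learning with errors is hard.

The barrier is a freezing transition: below it, every factor is frozen. Using contiguity with a planted model, we also show that almost all perfect matchings stay frozen up to $n^{k-1}$ edges, far inside the range where our algorithm succeeds.
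\end{abstract}

\section{Introduction}

Statistical physicists have long proposed that random constraint satisfaction problems become hard when their solutions \emph{freeze}, meaning that most variables cannot be altered by any sequence of small changes \cite{ZK}. Two densities are candidates for this barrier. At the \emph{rigidity threshold} a typical solution becomes frozen, and at the \emph{freezing threshold} all solutions do. Ayre and Greenhill \cite{AG} located the rigidity threshold for hypergraph colourings by moving to a planted model and showing that it contains essentially no small \emph{flippable sets}.

We bring this method to spanning structures. Shamir's problem asks when a random $k$-uniform hypergraph has a perfect matching, and the analogous question for graphs concerns triangle factors. Johansson, Kahn and Vu \cite{JKV} found both thresholds, but neither their proof nor the later ones \cite{FKNP,Kahn,PP} yields an efficient algorithm. It has remained open whether these structures can be found anywhere near the density at which they appear. We give a negative answer for stable and low-degree algorithms, and a conditional negative answer for all polynomial-time algorithms in the case of perfect matchings. We also identify the density at which the problem becomes easy, which turns out to be the freezing threshold.

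Throughout, $k$ and $r$ are fixed integers with $2\leq k\leq r$ and $r\geq3$, and $r$ divides $n$. Let $\cH(n,p)$ be the $k$-uniform hypergraph on $[n]=\{1,\dots,n\}$ that contains each $k$-set independently with probability $p$. A \emph{tile} is an $r$-set all of whose $k$-subsets are edges, and a \emph{factor} is a partition of $[n]$ into tiles. Thus $k=r$ gives perfect matchings and $k=2$ gives $K_r$-factors of graphs. Put $b=\binom rk$. By \cite{JKV}, the threshold for the existence of a factor is
\[
p_{\rm s}=\big(n^{1-r}\ln n\big)^{1/b}.
\]

\textbf{Notation.} Limits are taken as $n\to\infty$, and w.h.p.\ means with probability $1-o(1)$. The letter $C$, and constants implicit in $O(\cdot)$, may depend on $k$, $r$ and the parameter $\eta$ below, and may change from line to line. We write $\sd$ for symmetric difference, $\|\cdot\|$ for the Euclidean norm, and $f\ll g$ for $f=o(g)$.

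\begin{definition}
A vertex is \emph{$L$-frozen} with respect to a factor $F$ if its tile in $F$ belongs to every factor that can be reached from $F$ through a sequence of factors, replacing at most $L$ tiles at each step.
\end{definition}

The relevant density $\pf$ and distance $\ell$ are given by
\begin{equation}\label{eq:pf}
\theta=\frac{b(r+k)}{r^2},\qquad \pf=n^{-1/\theta},\qquad \ell=\ell(n,p)=c_0\big(n^rp^{2b}\big)^{-1/(r-2)},
\end{equation}
where $c_0=c_0(k,r)>0$ is a small constant fixed in Section~\ref{sec:first}. For perfect matchings $\pf=n^{-k/2}$, whereas $p_{\rm s}=n^{1-k}\ln n$. For triangle factors $\pf=n^{-3/5}$. In every case $\pf/p_{\rm s}$ grows like a power of $n$. Since $2\leq r\theta\leq2b$, we have $\ell\geq c_0n^{2\eta/(r-2)}$ whenever $p\leq n^{-\eta}\pf$. When $p=\Theta(p_{\rm s})$ we have $\ell=\Theta\big(n/(\ln n)^{2/(r-2)}\big)$.

\begin{theorem}\label{thm:freeze}
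Fix $\eta>0$.
\begin{enumerate}[\rm(a)]
\item If $p\leq c_0\pf$ and $\omega\to\infty$, then w.h.p.\ all but at most $\omega$ vertices of $\cH(n,p)$ are $\ell$-frozen with respect to every factor.
\item If $n^\eta\pf\leq p\leq1/2$, then w.h.p.\ $\cH(n,p)$ has a factor with respect to which only $o(n)$ vertices are $(\ln n)^C$-frozen.
\end{enumerate}
\end{theorem}

An \emph{algorithm} $\cA$ maps a hypergraph $H$ and an independent random seed to a real vector $\cA(H)$ indexed by the $r$-subsets of $[n]$. A factor is identified with its indicator vector. To allow for rounding and for some repair of the output, we measure the distance from a vector $x$ to a factor $F$ by
\[
\err(x,F)=|\{T\in F:x_T<1\}|+|\{T\notin F:x_T>1/2\}|.
\]

\begin{definition}\label{def:stable}
Let $H\sim\cH(n,p)$, and form $H'$ by resampling the status of each $k$-set independently with probability $1/n$. An algorithm $\cA$ is \emph{$L$-stable} if w.h.p.\ $\|\cA(H)-\cA(H')\|^2\leq L$, where both runs use the same seed.
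\end{definition}

This perturbation destroys $O(1)$ tiles of any given factor in expectation. A stable algorithm is one that responds with a small change. Our main result is that $\pf$ is the threshold for such algorithms.

\begin{theorem}\label{thm:main}
Fix $\eta>0$ and let $H\sim\cH(n,p)$.
\begin{enumerate}[\rm(a)]
\item If $p\leq c_0\pf$ and $\cA$ is $L$-stable with $1\leq L\ll\ell$, then w.h.p.\ no factor $F$ of $H$ satisfies $\err(\cA(H),F)\leq\ell/2$. No restriction is placed on the running time of $\cA$.
\item If $p\geq n^\eta\pf$, then there is a $(\ln n)^C$-stable polynomial-time algorithm that w.h.p.\ outputs a factor of $H$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ld}
Let $p\leq c_0\pf$ and $1\leq D\ll\ell$. Suppose that, for each seed, the coordinates of $\cA$ are polynomials of degree at most $D$ in the edge indicators, and that $\E\|\cA(H)\|^2=O(n)$. Then w.h.p.\ no factor $F$ of $H$ satisfies $\err(\cA(H),F)\leq\ell/2$. At $p=\Theta(p_{\rm s})$ this covers every degree $D\ll n/(\ln n)^{2/(r-2)}$.
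\end{corollary}

An unconditional lower bound against all polynomial-time algorithms would imply ${\rm P}\neq{\rm NP}$, and we do not prove one. For perfect matchings we can offer a reduction instead. Take a dimension $d$, a modulus $Q$, a coefficient set $\Lambda\subseteq\mathbb Z_Q\setminus\{0\}$ and a secret $s\in\mathbb Z_Q^d$. A sample of \emph{$k$-sparse learning with errors} (LWE) consists of $k$ independent uniform pairs $(i_j,a_j)\in[d]\times\Lambda$ together with
\[
y=a_1s_{i_1}+\dots+a_ks_{i_k}+\xi\pmod Q.
\]
The errors $\xi$ are independent integers with mean zero and variance at most $\sigma^2$, where $\sigma\geq1$. The task is to distinguish such samples from ones in which $y$ is uniform and independent of everything else.

\begin{theorem}\label{thm:lwe}
Let $k=r$, $n=d|\Lambda|$, $Q\geq10\sigma\sqrt n$ and $n^{-k}\ll p\leq1/2$. Suppose that a polynomial-time algorithm finds a perfect matching of $\cH(n,p)$ with probability at least $\delta$. Then, for every secret, a polynomial-time test using $\lceil pn^k\rceil$ samples solves $k$-sparse LWE with advantage at least $\delta^2/4-o(1)$.
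\end{theorem}

Consider the hypothesis that, for fixed $\varepsilon>0$, no polynomial-time test achieves constant advantage from $d^{k/2-\varepsilon}$ samples when $\sigma=d^{\varepsilon}$, the errors are discrete Gaussian and $Q$ is polynomial in $d$. The exponent $k/2$ is the familiar barrier for sparse noisy linear equations. For $\Lambda=\{1\}$ the hypothesis rules out polynomial-time algorithms for all $p\leq n^{-\eta}\pf$, matching Theorem~\ref{thm:main}(b). For $\Lambda=\mathbb Z_Q\setminus\{0\}$ it is a form of the assumption of Jain, Lin and Saha \cite{JLS}, with the positions drawn independently rather than without replacement. In that case take a prime $Q$ between $100d\sigma^2$ and $200d\sigma^2$. Then $p=\Theta(p_{\rm s})$ requires only $d^{2+2\varepsilon+o(1)}$ samples, so this version rules out polynomial-time algorithms at Shamir's threshold for every $k\geq5$.

Finally, we compare freezing with rigidity when $k=r$. There are two natural distributions on pairs $(H,M)$, where $H$ has $m$ edges and $M$ is a perfect matching of $H$. The \emph{random matching model} is generated as follows.
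\begin{enumerate}
\item[\textbf{RM1:}] Pick $H$ uniformly among the hypergraphs with $m$ edges that have a perfect matching.
\item[\textbf{RM2:}] Pick $M$ uniformly among the perfect matchings of $H$.
\end{enumerate}
The \emph{planted model} reverses the order.
\begin{enumerate}
\item[\textbf{PL1:}] Pick a uniformly random partition $M$ of $[n]$ into $k$-sets.
\item[\textbf{PL2:}] Form $H$ by adding $m-n/k$ further edges uniformly at random.
\end{enumerate}
Following \cite{AG,BCE}, we prove a statement in the second model and transfer it to the first by contiguity.

\begin{theorem}\label{thm:typical}
Let $k=r$ and $n^{3/2-k}\ll p\ll n^{-1}$, and let $M$ be a uniformly random perfect matching of $\cH(n,p)$. There is a constant $c_1>0$ such that w.h.p.\ every vertex is $c_1(np)^{-1/(k-2)}$-frozen with respect to $M$.
\end{theorem}

So between $n^{k/2+\eta}$ and $n^{k-1-\eta}$ edges a typical perfect matching is completely frozen, yet perfect matchings are easy to find. Here rigidity is not the algorithmic barrier.

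After reviewing earlier work in Section~\ref{sec:related}, we derive the negative results in Section~\ref{sec:outline}. The two estimates used there are established in Section~\ref{sec:moments}. Section~\ref{sec:alg} gives the algorithm and proves part (b) of Theorems~\ref{thm:freeze} and~\ref{thm:main}.

\section{Related work}\label{sec:related}

Schmidt and Shamir \cite{SS} used the second moment method to show that $m\gg n^{3/2}$ edges suffice for a perfect matching. Frieze and Janson \cite{FJ} and Kim \cite{Kim} lowered the exponent before the threshold was found in \cite{JKV} and sharpened by Kahn \cite{Kahn}. Frieze and Sorkin \cite{FS} gave efficient algorithms for related three-dimensional assignment problems.

The closest positive results use absorption \cite{RRS}. Krivelevich \cite{Kri} built triangle factors at $p=Cn^{-3/5}$ from trees of \emph{diamonds}, that is, pairs of triangles sharing an edge. The exponent $k/2$ appears in the work of Ferber and Kwan \cite{FK} as the limit for absorbers of bounded size. We use Krivelevich's diamonds, and Montgomery's idea \cite{Mon} of attaching absorbers to a flexible template. The range of densities in Theorem~\ref{thm:main}(b) is therefore the one these methods suggest. Its new feature is stability, and part (a) shows that no stable method improves on their exponents.

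Rigidity was studied through planted models by Achlioptas and Coja-Oghlan \cite{AC}, Molloy \cite{Mol}, Molloy and Restrepo \cite{MR}, and Ayre and Greenhill \cite{AG}. See also \cite{WYYZ} for $k$-SAT and \cite{GL} for perceptrons. Flippable sets come from \cite{MR,AG}, and transfer by contiguity from Bapst, Coja-Oghlan and Efthymiou \cite{BCE}. Braunstein et al.\ \cite{BDSZ} predicted the freezing threshold for hypergraph $2$-colouring. When $k=r$ our flippable sets give even covers, whose typical size is familiar from \cite{FKO}.

Lower bounds through stability go back to Gamarnik and Sudan \cite{GS}, and were extended to low-degree polynomials in \cite{GJW}. Our resampling argument follows the scheme of Huang and Sellke \cite{HS} and of Gong, Huang, Li and Sellke \cite{GHLS}, who showed that stable algorithms cannot reliably find \emph{isolated} perceptron solutions. In the perceptron other solutions are easy to find at low densities. Here every solution is frozen, so the bound applies to the search problem itself. We are not aware of an earlier lower bound of this kind for factors. Some easy problems defeat stable algorithms \cite{LS}, which is one reason to include Theorem~\ref{thm:lwe}. Its proof is the standard dual attack on LWE \cite{MiR}, with a pair of perfect matchings supplying the short dual vector.

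\section{Outline of the hardness argument}\label{sec:outline}

Call a nonempty vertex set \emph{flippable} if it has two partitions into tiles with no tile in common. If $F\neq F'$ are factors, then the tiles of $F\setminus F'$ cover a flippable set of size $r|F\setminus F'|$. The first estimate we need, proved in Section~\ref{sec:first}, says that small flippable sets are rare.

\begin{proposition}\label{prop:flip}
If $p\leq c_0\pf$ and $1\leq t\leq\ell(n,p)$, then the expected number of flippable sets of size $rt$ in $\cH(n,2p)$ is at most $2^{-t}$.
\end{proposition}

The second, proved in Section~\ref{sec:second}, is a strong form of contiguity.

\begin{proposition}\label{prop:contig}
If $k=r$ and $m\gg n^{3/2}$, then a uniformly random hypergraph with $m$ edges w.h.p.\ has a perfect matching, and the total variation distance between the random matching model and the planted model tends to zero.
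\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:freeze}(a)]
A vertex that fails to be $\ell$-frozen with respect to some factor lies in a flippable set of size at most $r\ell$. Adding edges preserves flippable sets. So by Proposition~\ref{prop:flip} the expected number of such vertices is at most $\sum_t rt2^{-t}=2r$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Say that $\cA$ \emph{succeeds} on $H$ if $\err(\cA(H),F)\leq\ell/2$ for some factor $F$ of $H$. Suppose that this has probability at least $\delta>0$ for infinitely many $n$, and consider only those $n$. Fix a large integer $w$. Starting from $H_0\sim\cH(n,p)$, apply the resampling of Definition~\ref{def:stable} repeatedly to obtain $H_1,\dots,H_w$. Each $k$-set is resampled at least once with probability $\varepsilon=1-(1-1/n)^w$.

Condition on the seed, on which $k$-sets are ever resampled, and on the status of all the others. Then $H_0$ and $H_w$ are independent and identically distributed. By Jensen's inequality, $\cA$ succeeds on both with probability at least $\delta^2$. In that case let $F$ and $F'$ be the lexicographically first factors witnessing the two successes.

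By stability and the triangle inequality, w.h.p.\ $\|\cA(H_0)-\cA(H_w)\|^2\leq w^2L\leq\ell/4$. Every $T\in F\sd F'$ either contributes to one of the two errors, or is a coordinate in which the two outputs differ by at least $1/2$. Hence, outside an event of probability $o(1)$,
\[
|F\setminus F'|=\tfrac12|F\sd F'|\leq\tfrac12\big(\ell/2+\ell/2+4\cdot\ell/4\big)=\ell.
\]

The factor $F$ is determined by $H_0$ and the seed. Given these, each edge of $H_0$ is absent from $H_w$ independently with probability $\varepsilon(1-p)\geq w/(4n)$. By the Chernoff bound, with conditional probability at least $1-\exp(-w/(32r))$, at least $w/(8r)$ of the $n/r$ tiles of $F$ lose an edge. None of these tiles belongs to $F'$.

If all these events occur, then $H_0\cup H_w$ has a flippable set of size $rt$ with $w/(8r)\leq t\leq\ell$. This union is distributed as $\cH(n,p')$ for some $p'\leq2p$, so Proposition~\ref{prop:flip} gives
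\[
\delta^2\leq\exp(-w/(32r))+2^{1-w/(8r)}+o(1).
\]
This is false when $w$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ld}]
For each seed, expand $\cA$ in the orthonormal product basis of the $p$-biased cube, with vector coefficients $\widehat\cA(S)$ indexed by sets $S$ of at most $D$ possible edges. Then
\[
\E\|\cA(H)-\cA(H')\|^2=2\,\E\sum_S\big(1-(1-1/n)^{|S|}\big)\|\widehat\cA(S)\|^2\leq\frac{2D}n\,\E\|\cA(H)\|^2=O(D).
\]
By Markov's inequality $\cA$ is $\sqrt{D\ell}$-stable, and Theorem~\ref{thm:main}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lwe}]
Identify $[d]\times\Lambda$ with $[n]$. A sample whose $k$ pairs are distinct then names a $k$-set. Take two disjoint batches of samples, with independent Poisson sizes of mean $\lambda=(n^k/k!)\ln(1/(1-p))$. As $2\lambda\leq pn^k/2$, w.h.p.\ enough samples are available. The $k$-sets named in the two batches form independent copies of $\cH(n,p)$.

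Run the algorithm on both copies, and reject unless it returns two perfect matchings $M_1,M_2$. Both runs succeed with probability at least $\delta^2$. This probability is the same under the two hypotheses, since the algorithm does not see the values $y$. For $e\in M_i$, let $y_{i,e}$ be the value of the first sample in batch $i$ that names $e$. Accept if
\[
Y=\sum_{e\in M_1}y_{1,e}-\sum_{e\in M_2}y_{2,e}
\]
is within $Q/4$ of $0$ modulo $Q$.

For LWE samples, each matching covers every pair $(i,a)$ exactly once, so the terms involving $s$ cancel. Thus $Y$ is congruent to a signed sum of $2n/k$ independent errors. By Chebyshev's inequality the test then rejects with conditional probability at most $32n\sigma^2/(kQ^2)<0.11$. For uniform samples $Y$ is uniform, and the test accepts with conditional probability at most $1/2+1/Q\leq0.6$. The advantage is therefore at least $0.29\delta^2-o(1)$.
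\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
Condition on the number of edges, which w.h.p.\ is $m=(1+o(1))p\binom nk\gg n^{3/2}$. By Proposition~\ref{prop:contig} we may work in the planted model. The number of partitions $M'$ of $[n]$ into $k$-sets with $|M\setminus M'|=t$ is at most $\binom{n/k}t(kt)^{kt}/t!\leq(Cnt^{k-2})^t$. Each is a matching of $H$ with probability at most $(m/\binom nk)^t$. So the expected number of such perfect matchings is at most $(Cnp\,t^{k-2})^t$.

If $c_1$ is small, this is at most $2^{-t}$ for all $t\leq c_1(np)^{-1/(k-2)}$. It also tends to zero for each fixed $t$. The sum over this range is therefore $o(1)$, and w.h.p.\ no step away from $M$ is possible.
\end{proof}

\section{Flippable sets and contiguity}\label{sec:moments}

\subsection{The first moment}\label{sec:first}

\begin{proof}[Proof of Proposition \ref{prop:flip}]
Put $\pi=2p$. We count pairs $(F,F')$ of partitions of a common $rt$-set into tiles, with no tile in common. There are at most $n^{rt}/t!$ choices for $F$, and its tiles are present with probability $\pi^{bt}$.

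Given $F$, a member $T$ of $F'$ meets exactly $j$ members of $F$ for some $2\leq j\leq r$. For each $j$ there are at most $2^{r^2}t^j$ such sets $T$. If the intersections have sizes $a_1,\dots,a_j$, then by convexity the number of $k$-subsets of $T$ that lie inside a member of $F$ is
\[
\sum_i\binom{a_i}k\leq\binom{r-j+1}k.
\]
The other $k$-subsets of $T$ are further edges that must be present, and different members of $F'$ share none of them. Using $t!\geq(t/e)^t$, the expected number of pairs is at most
\[
\frac{(n^r\pi^b)^t}{t!}\cdot\frac1{t!}\bigg(\sum_{j=2}^r2^{r^2}t^j\pi^{\,b-\binom{r-j+1}k}\bigg)^t\leq\bigg(e^22^{r^2}\sum_{j=2}^r\varphi_j\bigg)^t,\qquad\text{where }\ \varphi_j=n^rt^{j-2}\pi^{\,2b-\binom{r-j+1}k}.
\]
The sequence $\ln\varphi_j$ is convex in $j$, so its maximum occurs at $j=2$ or $j=r$. Since $2b-\binom{r-1}k=b+\binom{r-1}{k-1}=r\theta$, it follows from (\ref{eq:pf}) that
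\[
\varphi_2=(\pi/\pf)^{r\theta}\leq(2c_0)^{r\theta},\qquad\varphi_r=n^rt^{r-2}\pi^{2b}\leq4^bc_0^{\,r-2}.
\]
Choose $c_0$ small enough that both bounds are at most $(2re^22^{r^2})^{-1}$.
\end{proof}

\subsection{The second moment}\label{sec:second}

The calculation below is essentially that of Schmidt and Shamir \cite{SS}. We give it because we need the exact limit of the ratio of moments.

\begin{proof}[Proof of Proposition \ref{prop:contig}]
Let $X$ count the perfect matchings of a uniformly random hypergraph $H$ with $m$ edges. A pair $(H,M)$ has probability $\PP[H]/\E X$ in the planted model, and $\PP[H]/(X\,\PP[X>0])$ in the random matching model. It therefore suffices to show that $X/\E X\to1$ in $L^2$, that is, $\E X^2\leq(1+o(1))(\E X)^2$.

Put $\nu=n/k$, $N=\binom nk$ and $u_i=(m-i)/(N-i)$. Let $P_j$ be the probability that two independent uniform partitions of $[n]$ into $k$-sets have exactly $j$ common members. Then
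\[
\frac{\E X^2}{(\E X)^2}=\sum_{j=0}^\nu P_jR_j,\qquad R_j=\prod_{i=0}^{\nu-j-1}\frac{u_{\nu+i}}{u_i}\prod_{i=\nu-j}^{\nu-1}\frac1{u_i}.
\]
In this range $u_{\nu+i}/u_i\leq\exp(-\nu/m+2\nu/N)$ and $1/u_i\leq N/(m-\nu)$. Also $\nu^2/N\to0$, since $k\geq3$. With $z=\nu^2/m$, this gives
\[
R_j\leq(1+o(1))\,e^{-z}\bigg(\frac{Ne^{\nu/m}}{m-\nu}\bigg)^j.
\]
Next, since $\binom{n-1}{k-1}=N/\nu$,
\[
P_j\leq\binom\nu j\prod_{i<j}\binom{n-ki-1}{k-1}^{-1}\leq\frac{\kappa_j}{j!}\bigg(\frac{\nu^2}N\bigg)^j,\qquad\kappa_j=\prod_{i<j}\binom{n-1}{k-1}\Big/\binom{n-ki-1}{k-1}.
\]
The $i$th factor of $\kappa_j$ is at most $(k\nu/(\nu-i))^{k-1}$, and it is $1+O(i/n)$ when $i\leq\nu/2$. As $\prod_{i<j}(\nu-i)\geq(\nu/e)^j$, we have $\kappa_j\leq C^j$ for all $j$. Moreover $\kappa_j=\exp(O(j^2/n))$ for $j\leq\nu/2$. Hence
\[
\frac{\E X^2}{(\E X)^2}\leq(1+o(1))\,e^{-z}\sum_j\kappa_j\frac{\tilde z^{\,j}}{j!},\qquad\tilde z=\frac{\nu^2e^{\nu/m}}{m-\nu}=z+O(n^3/m^2)=z+o(1).
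\]
Because $z\ll\sqrt n$, we can choose $J$ with $1+z\ll J\ll\sqrt n$. The terms with $j\leq J$ sum to at most $(1+o(1))e^{\tilde z}$. The others sum to at most $\sum_{j>J}(Ce\tilde z/j)^j=o(1)$.
\end{proof}

\section{The stable algorithm}\label{sec:alg}

From now on $p\geq n^\eta\pf$. Decreasing $\eta$ if necessary, we assume that $\theta\eta\leq1$, and we set
\[
h=\lceil4/(\theta\eta)\rceil,\qquad\gamma=\theta\eta/8.
\]
The algorithm reserves absorbers for the edges of a fixed template, covers nearly all other vertices by tiles, and then uses the template to finish. All of the embedding is done in $O(\ln\ln n)$ parallel rounds. Each round enlarges a discrepancy between two runs by only a constant factor in expectation, apart from a polylogarithmic additive term, and this is the source of stability.

\subsection{Diamonds and absorbers}

A \emph{gadget} is a $k$-uniform hypergraph with some distinguished vertices, called \emph{roots}, such that no edge contains two roots. The other vertices form its \emph{interior}. We use two gadgets. The first is a tile with one root.

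The second is built from \emph{diamonds}. A diamond is the union of two tiles $S\cup\{x\}$ and $S\cup\{y\}$, where $|S|=r-1$. Start from a central tile $\{z_{1,0},\dots,z_{r,0}\}$. For each $i\in[r]$ attach a path of $h$ diamonds, using new vertices, in which the $j$th diamond has tiles $S_{i,j}\cup\{z_{i,j-1}\}$ and $S_{i,j}\cup\{z_{i,j}\}$. The result is the \emph{absorber}, and its roots are $z_{1,h},\dots,z_{r,h}$. It can be tiled in two ways.
\begin{itemize}
\item In the \emph{off} state, the tiles $S_{i,j}\cup\{z_{i,j-1}\}$ partition the interior.
\item In the \emph{on} state, the central tile and the tiles $S_{i,j}\cup\{z_{i,j}\}$ partition the interior together with the roots.
\end{itemize}

For a set $B$ of interior vertices, let $e(B)$ count the edges inside $B$, and let $e^+(B)$ count the edges inside the union of $B$ and the roots.

\begin{lemma}\label{lem:sparse}
In both gadgets, every nonempty set $B$ of interior vertices satisfies $e(B)\leq\theta(|B|-1)$ and $e^+(B)\leq\theta(1+1/h)|B|$.
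\end{lemma}

\begin{proof}
Call a hypergraph \emph{sparse} if every nonempty vertex set $B$ spans at most $\theta(|B|-1)$ edges. Let $f(i)=\binom ik(i+k)/i^2$, so that $f(r)=\theta$. The function $f$ vanishes for $1\leq i<k$. It is increasing for $i\geq k$, since there
\[
\frac{f(i+1)}{f(i)}>\frac{i+1}{i+1-k}\cdot\frac{i^2}{(i+1)^2}\geq\frac{i^2}{i^2-1}.
\]
In a diamond, a set consisting of $x$, $y$ and $i-1$ vertices of $S$ spans $\binom ik+\binom{i-1}{k-1}=if(i)\leq\theta i$ edges. Any other set lies inside one tile. If it has $i\geq k$ vertices then it spans $\binom ik\leq(i-1)f(i)$ edges, because $i^2\leq(i-1)(i+k)$. So tiles and diamonds are sparse. Gluing two sparse hypergraphs at a single vertex gives a sparse hypergraph, so the absorber is sparse too. This proves the first bound.

For the second, consider a component of the hypergraph induced on $B$ and the roots. If it has $u$ interior vertices and $j$ roots, then it spans at most $\theta(u+j-1)$ edges. This is at most $\theta u$ when $j\leq1$. When $j\geq2$, the component contains the cut vertices $z_{i,0},\dots,z_{i,h-1}$ for each of its roots $z_{i,h}$, so $j\leq u/h$. Summing over the components gives the bound.
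\end{proof}

\subsection{One round of embedding}

Fix one of the gadgets, with $v$ interior vertices and $g$ edges. A \emph{task} is a tuple of distinct vertices of $[n]$, one for each root. An \emph{embedding} for a task is an injection from the gadget into $[n]$ that sends the roots to the task. It is \emph{present} in a hypergraph $G$ if it sends edges to edges.

A \emph{round} takes a set $X$ of pairwise disjoint tasks, a \emph{pool} $U\subseteq[n]$ disjoint from these tasks, and a hypergraph $G$. It also uses a uniformly random ordering of all embeddings for all possible tasks. Each task in $X$ \emph{selects} its first embedding that is present in $G$ and has interior in $U$, if there is one. A selected embedding is \emph{accepted} if its interior is disjoint from those of all other selected embeddings.

In the next two lemmas the tasks and pools are fixed, and $G\sim\cH(n,\pi)$ with $\pi\geq n^{\eta/2}\pf$.

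\begin{lemma}\label{lem:round}
There is a constant $C_1\geq1$ such that, if $|U|\geq n^{1-\gamma}$, then each task in $X$ ends the round without an accepted embedding with probability at most $C_1|X|/|U|$.
\end{lemma}

\begin{proof}
Let $u=|U|$. Our choice of $h$ and $\gamma$ gives $u\pi^{\theta(1+1/h)}\geq n^{\theta\eta/2-1/h-\gamma}\geq n^\gamma$. By Lemma~\ref{lem:sparse}, every nonempty set $B$ of interior vertices satisfies
\begin{equation}\label{eq:B}
u^{|B|}\pi^{e^+(B)}\geq n^\gamma,\qquad u^{|B|}\pi^{e(B)}\geq u.
\end{equation}
For a task $x$, let $N_x$ count its present embeddings with interior in $U$. Its mean is $\mu=\Theta(u^v\pi^g)$. Janson's inequality \cite[Theorem 2.14]{JLR} states that $\PP[N_x\leq\mu/2]\leq\exp(-\mu^2/(8\overline\Delta))$. Here $\overline\Delta$ is the expected number of ordered pairs of such present embeddings that share an edge, including equal pairs.

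Classify a pair by the set $B$ of interior vertices that the first embedding sends into the image of the second. For each $B$ there are $O(u^{2v-|B|})$ pairs, and each shares at most $e^+(B)$ edges. Hence $\overline\Delta=O(\mu^2n^{-\gamma})$ by (\ref{eq:B}), and $\PP[N_x\leq\mu/2]\leq\exp(-n^{\gamma/2})$.

Now take two distinct tasks $x,y\in X$. They are disjoint from each other and from $U$, so an edge shared by an embedding for $x$ and an embedding for $y$ contains no root. Such a pair therefore shares at most $e(B)$ edges. By (\ref{eq:B}), the expected number of present pairs whose interiors meet is $O(\mu^2/u)$. Given $G$, the two tasks select independently and uniformly. So their selections meet with probability at most
\[
2\exp(-n^{\gamma/2})+(4/\mu^2)\cdot O(\mu^2/u)=O(1/u).
\]
A union bound over $y$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sens}
Let $\cK$ be a fixed family of at most $n^{k-1}$ $k$-sets. Suppose that $|X|\leq|U|$, $|X'|\leq|U'|$ and $|U'|\geq\max\{k,n/(\ln n)^a\}$. Let $\cS$ and $\cS'$ be the sets of embeddings accepted on the inputs $(X,U,G)$ and $(X',U',G\setminus\cK)$, using the same ordering. Then
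\[
\E|\cS\sd\cS'|\leq C\big(|X\sd X'|+|U\sd U'|+(\ln n)^{a(k-1)}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of embeddings selected on exactly one of the two inputs. A member of $\cS\setminus\cS'$ that is not in $\mathcal D$ is selected on both inputs. Its interior must then meet that of an embedding selected only on the second input. The interiors in $\cS$ are disjoint, so each member of $\mathcal D$ meets at most $v$ of them. Arguing in the same way for $\cS'\setminus\cS$, we get $|\cS\sd\cS'|\leq(v+1)|\mathcal D|$.

We bound $\E|\mathcal D|$ by passing through the intermediate input $(X',U',G)$. The joint law of $G$ and the ordering is invariant under permutations of the pool. So on the inputs $(X,U,G)$ and $(X',U',G)$, the selection of a given task, conditional on existing, is a uniformly random injection of the interior into the pool.

First compare $(X,U,G)$ with $(X',U',G)$. A task in $X\cap X'$ behaves differently on these inputs only if one of its selections uses a vertex outside the other pool. This has probability at most $v|U\setminus U'|/|U|+v|U'\setminus U|/|U'|$. As $|X\cap X'|\leq\min\{|U|,|U'|\}$, the expected number of such tasks is at most $v|U\sd U'|$. There are a further $|X\sd X'|$ tasks that occur on only one input.

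Next compare $(X',U',G)$ with $(X',U',G\setminus\cK)$. A selection changes only if it uses a member of $\cK$. A gadget edge with no root is sent into $\cK$ with probability at most $|\cK|/\binom{|U'|}k$. A gadget edge whose root is sent to the vertex $x$ is sent into $\cK$ with probability at most $\deg_{\cK}(x)/\binom{|U'|}{k-1}$. There are at most $|U'|$ tasks, and they are disjoint. So the expected number of changed selections is $O(|\cK|/|U'|^{k-1})=O((\ln n)^{a(k-1)})$.
\end{proof}

\subsection{The template}

The template is an auxiliary $r$-uniform hypergraph. Its edges need not be tiles, because absorbers will stand in for them.

\begin{lemma}\label{lem:template}
Let $Z$ be a set whose size is a power of two. There is an $r$-uniform hypergraph $\mathcal T$ of maximum degree $O(1)$ on a vertex set $Z\cup Z^+$, where $|Z^+|=r(r-1)(|Z|-1)$, and a matching $M(Y)$ of $\mathcal T$ for each $Y\subseteq Z$, such that
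\begin{enumerate}[\rm(i)]
\item if $r$ divides $|Y|$, then $M(Y)$ covers exactly $Y\cup Z^+$;
\item $|M(Y)\sd M(Y')|\leq2r|Y\sd Y'|\log_2|Z|$ for all $Y,Y'\subseteq Z$.
\end{enumerate}
Both $\mathcal T$ and $M(Y)$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Take a complete binary tree whose leaves are the elements of $Z$. Each leaf has one \emph{output}, namely itself. Each internal node has $r-1$ new vertices as outputs, and each such output $x$ has its own set $B_x$ of $r-1$ further new vertices. The \emph{inputs} of an internal node are the outputs of its two children. At this node, $\mathcal T$ has as edges all $r$-sets of inputs, and all sets $B_x\cup\{y\}$ in which $x$ is an output of the node and $y$ is either $x$ or an input.

Given $Y$, declare the leaves in $Y$ \emph{active}, and process the internal nodes from the bottom up. A node has at most $2r-2$ active inputs. If it has at least $r$, put the first $r$ of them into $M(Y)$ as one edge. Let $y_1,\dots,y_j$ be the active inputs that remain, so that $j\leq r-1$, and let $x_1,\dots,x_{r-1}$ be the outputs. For $i\leq j$, add $B_{x_i}\cup\{y_i\}$ to $M(Y)$ and declare $x_i$ active. For $i>j$, add $B_{x_i}\cup\{x_i\}$.

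Every active output is covered at the parent node, and every other vertex of $Z^+$ is covered at its own node. The number of active outputs of a node is the residue modulo $r$ of the number of leaves of $Y$ below it. If $r$ divides $|Y|$ then the top node has no active output, which proves (i). Changing the status of one leaf affects only its $\log_2|Z|$ ancestors, and each node contributes at most $r$ edges. This proves (ii).
\end{proof}

\subsection{Assembling a factor}

Let $|Z|$ be the largest power of two not exceeding $n/\ln n$, and place the template on a fixed subset of $[n]$. Split its edges greedily into $O(1)$ matchings, and regard each edge, in increasing order, as a task for the absorber. Set
\[
\beta=1/(8rC_1),\qquad a=12/\beta,\qquad R_0=\lceil3\ln\ln n\rceil,\qquad R_1=\lceil a\ln\ln n\rceil,
\]
where $C_1$ is valid in Lemma~\ref{lem:round} for both gadgets. The algorithm has four stages.
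\begin{enumerate}
\item[\textbf{A1:}] For each of the matchings in turn, run $R_0$ rounds with the absorber. The tasks are the edges of the matching that have no accepted absorber yet. The pool consists of the vertices outside the template and outside all absorbers accepted so far.
\item[\textbf{A2:}] Let $W$ be the pool left by A1. Run $R_1$ rounds with the rooted tile. In each, mark every vertex independently with probability $\beta$. The tasks are the marked vertices of $W$, and the pool is the rest of $W$. After the round, delete the accepted tiles from $W$.
\item[\textbf{A3:}] Run $R_0$ rounds with the rooted tile. The tasks are the vertices of $W$ that are still uncovered. The pool consists of the vertices of $Z$ not yet used in this stage.
\item[\textbf{A4:}] If a task of A1 or A3 is unfinished, output the zero vector. Otherwise let $Y$ be the set of vertices of $Z$ not used in A3. Output the tiles accepted in A2 and A3, together with the tiles of every absorber, in the on state if its template edge lies in $M(Y)$ and in the off state otherwise.
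\end{enumerate}

Let $R=O(\ln\ln n)$ be the total number of rounds. Each round uses its own ordering and its own hypergraph, obtained as follows. Define $\pi$ by $(1-\pi)^R=1-p$, so that $\pi\geq p/R\geq n^{\eta/2}\pf$. For each $k$-set $e$, the seed contains a set $I_e\subseteq[R]$ that includes each element independently with probability $\pi$, conditioned on being nonempty. Round $i$ uses $G_i=\{e\in H:i\in I_e\}$. If $H\sim\cH(n,p)$, then $G_1,\dots,G_R$ are independent copies of $\cH(n,\pi)$.

The gadgets have bounded size, so the running time is polynomial. Call a round \emph{regular} if $|U|\geq2n/(\ln n)^a$ and $|X|\leq|U|/2$.

\begin{lemma}\label{lem:success}
W.h.p.\ every round is regular and the output is a factor of $H$.
\end{lemma}

\begin{proof}
First consider any batch of $R_0$ rounds in which the pool never has fewer than $u\geq n^{1-\gamma}$ vertices, and which starts with $O(u/\ln n)$ tasks. We claim that w.h.p.\ all tasks finish. Let $x_i$ be $C_1/u$ times the number of tasks left after $i$ rounds. By Lemma~\ref{lem:round}, the conditional expectation of $x_{i+1}$ given the past is at most $x_i^2$. Take a deterministic $\alpha_0=O(1/\ln n)$ with $x_0\leq\alpha_0$, and put $\alpha_{i+1}=\alpha_i^{3/2}$. Markov's inequality gives
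\[
\PP[x_i\leq\alpha_i,\ x_{i+1}>\alpha_{i+1}]\leq\alpha_i^{1/2},
\]
and these probabilities sum to $o(1)$. Since $(3/2)^{R_0}>\ln n$, we have $\alpha_{R_0}<1/n$, which proves the claim.

In A1 there are $O(n/\ln n)$ tasks, and the pool always has at least $n/2$ vertices. So these rounds are regular, and w.h.p.\ every template edge receives an absorber.

Consider a round of A2 that starts with $|W|\geq n2^{-R_1-1}$. By the Chernoff bound, $\beta|W|/2\leq|X|\leq2\beta|W|$ with probability at least $1-\exp(-\sqrt n)$. In that case the round is regular and deletes at most $r|X|\leq|W|/2$ vertices. Also $C_1|X|/|U|\leq1/2$, so by Lemma~\ref{lem:round} it deletes at least $\beta|W|/4$ vertices in expectation. By induction, w.h.p.\ all rounds of A2 are regular, and at the end of the stage
\[
\E|W|\leq(1-\beta/4)^{R_1}n+o(1)\leq n/(\ln n)^3+o(1).
\]
Thus w.h.p.\ A3 starts with at most $n/(\ln n)^2$ tasks. Its pool then never falls below $|Z|/2\geq n/(4\ln n)$. So its rounds are regular, and by the claim w.h.p.\ all its tasks finish.

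The set $[n]$ is now partitioned into the accepted tiles, the interiors of the absorbers, $Z^+$ and $Y$. Every part other than $Y$ has size divisible by $r$, and hence so does $Y$. By Lemma~\ref{lem:template}(i), the roots of the absorbers in the on state partition $Y\cup Z^+$. The output is therefore a factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
It remains to prove stability. Define the \emph{record} of a run to be the set of pairs $(i,\phi)$ such that the embedding $\phi$ is accepted in round $i$. Let $(H,H')$ be as in Definition~\ref{def:stable}, and let $\cK$ be the family of $k$-sets that are resampled and become non-edges. Then $H\cap H'=H\setminus\cK$. The family $\cK$ is independent of $H$ and of the seed, and w.h.p.\ $|\cK|\leq n^{k-1}$. Condition on such a family.

Run the algorithm on $H$ and on $H\setminus\cK$ with the same seed, so that round $i$ uses $G_i$ in the first run and $G_i\setminus\cK$ in the second. Let $\Delta_i$ be the size of the symmetric difference of the two records after $i$ rounds. The tasks and pools $(X,U)$ and $(X',U')$ of round $i$ are independent of $G_i$ and of the $i$th ordering. They satisfy
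\[
|X\sd X'|+|U\sd U'|\leq C\Delta_{i-1}.
\]
Let $\mathcal E_i$ be the event that rounds $1,\dots,i$ of the first run are regular and that $\Delta_0,\dots,\Delta_{i-1}\leq\sqrt n$. This event is also independent of $G_i$ and of the $i$th ordering, and on it the hypotheses of Lemma~\ref{lem:sens} hold in round $i$. Hence
\[
\E[\Delta_i\mathbf 1_{\mathcal E_i}]\leq C\,\E[\Delta_{i-1}\mathbf 1_{\mathcal E_{i-1}}]+C(\ln n)^{a(k-1)}.
\]
As $\Delta_0=0$ and $R=O(\ln\ln n)$, it follows that $\E[\Delta_i\mathbf 1_{\mathcal E_i}]\leq(\ln n)^{O(1)}$ for all $i\leq R$. By Lemma~\ref{lem:success} and Markov's inequality, w.h.p.\ $\mathcal E_R$ holds and $\Delta_R\leq(\ln n)^{O(1)}$.

The pair $(H,H')$ is exchangeable, so the same bound holds between the records for $H'$ and $H\cap H'$. Thus w.h.p.\ the records for $H$ and $H'$ differ in $\Delta\leq(\ln n)^{O(1)}$ entries. By Lemma~\ref{lem:success}, w.h.p.\ both of these runs output factors. Their sets $Y$ differ in $O(\Delta)$ vertices, so by Lemma~\ref{lem:template}(ii) only $O(\Delta\ln n)$ template edges change state. The two factors therefore differ in $O(\Delta\ln n)=(\ln n)^{O(1)}$ tiles.
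\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freeze}(b)]
Choose $p_1\in[p/2,p]$ with $p_1+p_1(1-p_1)/n=p$, and let $(H,H')$ be the pair of Definition~\ref{def:stable} at density $p_1$. Then $H\cup H'\sim\cH(n,p)$. Apply Theorem~\ref{thm:main}(b) with $\eta/2$ in place of $\eta$. W.h.p.\ the algorithm returns factors $F$ of $H$ and $F'$ of $H'$ with $|F\setminus F'|\leq L=(\ln n)^C$. In that case every tile of $F$ whose vertices are $L$-frozen in $H\cup H'$ also belongs to $F'$.

Given $H$, $H\cup H'$ and the seed, each edge of $H$ is absent from $H'$ independently with probability $(1-p_1)/n\geq1/(2n)$. Fix $\delta>0$. If at least $\delta n$ vertices are $L$-frozen with respect to $F$ in $H\cup H'$, then with conditional probability at least $1-\exp(-\delta/(2r))$ one of their tiles loses an edge, and so cannot belong to $F'$. It follows that $\delta n$ or more vertices are $L$-frozen only with probability $o(1)$. As $\delta$ was arbitrary, the theorem follows.
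\end{proof}

\end{document}
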